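\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title[Spin 4-manifolds with almost nonnegative Ricci curvature]
{On spin 4-manifolds with almost nonnegative Ricci curvature}
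\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a noncollapsed spin $4$-manifold with nonzero $\widehat A$-genus, Ricci curvature bounded below and almost nonnegative scalar curvature is diffeomorphic to a $K3$ surface. This removes the upper Ricci bound from a theorem of Kapovitch and Lott. The volume bound cannot be removed: every $K3\,\#\,k(S^2\times S^2)$ is almost Ricci-flat.
\end{abstract}
\maketitle

\section{Introduction}

A closed spin $4$-manifold with nonzero $\widehat A$-genus and nonnegative scalar curvature carries a parallel spinor, and is therefore a $K3$ surface. Kapovitch and Lott proved a pinched version of this fact \cite[Theorem 1.1]{KL19}. The scalar curvature may be slightly negative, provided that the diameter and the Ricci curvature are bounded above and the volume is bounded below. These hypotheses bound the Ricci curvature on both sides, and the proof rests on the orbifold compactness theory that is then available.

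Kapovitch and Lott asked whether a lower Ricci bound would be enough, with or without the volume bound. Lott had earlier asked whether $K3\,\#\,(S^2\times S^2)$ has almost nonnegative Ricci curvature \cite[Question 3 and the example after it]{Lo00}. We answer these questions. Below we state the results, sketch the main argument and describe related work.

\subsection{Statement of results}

We write $S$ for the scalar curvature and $\lambda(g)$ for the lowest eigenvalue of $-4\Delta+S$. Note that $\lambda(g)\ge\min S$.

\begin{thm}\label{main}
For every $v>0$ and $\Lambda<\infty$ there is an $\eps=\eps(v,\Lambda)>0$ such that the following holds. Let $(M,g)$ be a closed connected Riemannian spin $4$-manifold with
\[
\widehat A(M)\neq0,\qquad \vol(M)\ge v,\qquad \diam(M)\le1,\qquad \Ric\ge-\Lambda g .
\]
If $S\ge-\eps$, or more generally if $\lambda(g)\ge-\eps$, then $M$ is diffeomorphic to a $K3$ surface.
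\end{thm}

This contains \cite[Theorem 1.1]{KL19}, because $\Ric\le\Upsilon g$ and $S\ge-1$ imply $\Ric\ge-(3\Upsilon+1)g$. It also gives a one-sided Ricci pinching theorem.

\begin{cor}\label{maincor}
For every $v>0$ there is an $\eps'>0$ such that a closed connected Riemannian spin $4$-manifold with $\widehat A(M)\ne0$, $\vol(M)\ge v$, $\diam(M)\le1$ and $\Ric\ge-\eps'g$ is diffeomorphic to a $K3$ surface.
\end{cor}

Without the volume bound the conclusion fails, even under two-sided Ricci pinching.

\begin{thm}\label{examples}
For every $k\ge0$ there is a $C_k<\infty$ such that, for all small $\delta>0$, the manifold $K3\,\#\,k(S^2\times S^2)$ has a Riemannian metric with
\[
\diam=1,\qquad |\Ric|\le C_k\delta,\qquad C_k^{-1}\delta\le\vol\le C_k\delta .
\]
\end{thm}

Thus $\eps'$ in Corollary \ref{maincor} is at most a constant times $v$. For $k\ge1$ these manifolds have no $SU(2)$-structure, so \cite[Question 3]{Lo00} has a negative answer.

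Say that $M$ has almost nonnegative Ricci curvature if, for every $\eps>0$, it has a metric with $\diam\le1$ and $\Ric\ge-\eps g$. Theorem \ref{examples} completes the topological classification in the presence of a nonzero $\widehat A$-genus.

\begin{cor}\label{classification}
The homeomorphism types of closed connected spin $4$-manifolds with nonzero $\widehat A$-genus and almost nonnegative Ricci curvature are exactly those of $K3\,\#\,k(S^2\times S^2)$, $k\ge0$.
\end{cor}

\begin{rmk}
The lower Ricci bound in Theorem \ref{main} is also needed. The construction of \cite{GL80} attaches a small $S^2\times S^2$ to a Ricci-flat $K3$ surface, with little change in the volume, the diameter and the minimum of $S$. We do not determine the best $\eps(v,\Lambda)$, nor the diffeomorphism types that occur in Corollary \ref{classification}.
\end{rmk}

\subsection{Outline of the proof of Theorem \ref{main}}

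As in \cite{KL19}, we take a sequence of counterexamples and study their harmonic spinors, which are almost parallel in $L^2$. We first show that a limit space on which the spinors become parallel is a Ricci-flat orbifold. In place of an a priori curvature bound, we use the ellipticity of the hyperk\"ahler equations in harmonic coordinates.

The main difficulty is to say anything about the bubbles that form at a singular point. Integral estimates at unit scale do not see them, and a lower Ricci bound does not make them Ricci-flat or give them a rate of decay. We prove that the neck joining a bubble to the rest of the manifold approaches a flat cone at the rate $r^{-5/2}$, in an $L^1$ sense. The proof plays the linearized inequality $\Ric\ge0$ against the linearized sharp isoperimetric inequality. Since the mass of an end appears at order $r^{-2}$, this rate is enough to show that the renormalized spinors become parallel on the bubble too.

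By induction, all bubbles are Ricci-flat orbifolds. We then show that the manifolds are diffeomorphic to gluings of these orbifolds. Any such gluing has noncollapsed almost Ricci-flat metrics, so the result of \cite{KL19} identifies it.

\subsection{Related results}

Lott treated the case of bounded sectional curvature in all dimensions \cite[Proposition 4]{Lo00}. Bubble trees for bounded Ricci curvature come from \cite{An90,AC91,Ba90,BKN89}, with the four-dimensional curvature estimate supplied by \cite{CN15}. With only a lower Ricci bound, noncollapsed $4$-manifolds can have arbitrarily large second Betti number \cite{Pe97}. Tian and Wang proved regularity for limits of manifolds that are almost Einstein in a sense defined by Ricci flow \cite{TW15}. Liu showed, under additional hypotheses, that a K\"ahler manifold with $\Ric\ge0$ and a Ricci-flat asymptotic cone is Ricci-flat \cite{Li24}. Proposition \ref{propagate} below is in the same spirit.

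Several of our tools are adapted from elsewhere. Lemmas \ref{transform} and \ref{smooth} are variants of the transformation theorem of \cite{CJN21} and the stability theorem of \cite[Appendix 1]{CC97}; see also \cite{HP23,HH22}. Hyperk\"ahler triples are treated as an elliptic system in \cite{Do06}. Decay on annuli by linearization appears in \cite{CT94} for Ricci-flat metrics. The use of a spinor flux at an end goes back to Witten \cite{Wi81} and Nakajima \cite{Na90}.

Anderson obtained collapsing almost Ricci-flat metrics by surgery on $T^4$, using the Schwarzschild metric \cite{An92}; see \cite{Lo20} for the general collapsing picture. To preserve the spin structure we use instead two Taub--NUT metrics of opposite orientation, as in the Kaluza--Klein dipole of \cite{GP83}. Taub--NUT metrics of a single orientation occur in Foscolo's collapsing $K3$ metrics \cite{Fo19}.

\subsection{Structure of the paper}

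Section \ref{sect1} contains the proof of Theorem \ref{main}. Theorem \ref{examples} and Corollary \ref{classification} are proved in Section \ref{sect2}, which is independent of Section \ref{sect1}.

\section{Proof of Theorem \ref{main}}\label{sect1}

Suppose that the theorem fails for some $v$ and $\Lambda$. We then have closed connected Riemannian spin $4$-manifolds $(M_i,g_i)$ such that
\begin{itemize}
\item $\widehat A(M_i)\ne0$, $\vol(M_i)\ge v$ and $\diam(M_i)\le1$,
\item $\Ric\ge-\Lambda g_i$ and $\lambda(g_i)\ge-1/i$, and
\item no $M_i$ is diffeomorphic to a $K3$ surface.
\end{itemize}
We pass to subsequences freely.

The symbol $\Psi$ denotes a positive quantity that tends to zero with the small parameter under discussion, usually $\delta$. An $\eps$-approximation between balls is a pointed $\eps$-Gromov--Hausdorff approximation. Put $\cV(p,r)=\vol B_r(p)/(c_4r^4)$, where $c_4$ is the volume of the Euclidean unit ball. We use the following standard facts about noncollapsed manifolds with a lower Ricci bound, and their limits \cite{CC96,CC97,Co97,Ch01,AH18}.
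\begin{itemize}
\item[(F1)] Volume converges. Tangent cones are metric cones. If the lower Ricci bounds tend to zero, then asymptotic cones are metric cones, and a limit with $\cV(p,\cdot)$ constant is a cone with vertex $p$. No such cone is a half-space. If a ball with almost nonnegative Ricci curvature is close to a Euclidean ball, then so are all smaller balls away from its boundary, at their own scales.
\item[(F2)] There are cutoff functions with controlled gradient and Laplacian. The Poincar\'e, Sobolev, mean value and Cheng--Yau inequalities hold. The Dirichlet Green function of a ball is $O(d^{-2})$.
\item[(F3)] Bounded functions whose Laplacians tend uniformly to zero subconverge to a harmonic function, locally uniformly and in $W^{1,2}$. Any harmonic function on the limit is locally a limit of harmonic functions.
\item[(F4)] Let $\Ric\ge-\delta$, let $x:B_2(p)\to\R^4$ be harmonic with $x(p)=0$, and put $G^{ab}=\langle\nabla x^a,\nabla x^b\rangle$. If $x$ is a $\delta$-approximation then $\fint|G-I|\le\Psi$ on a smaller ball. If $\fint|G-I|\le\delta$ then $x$ is a $\Psi$-approximation on a smaller ball.
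\end{itemize}

\subsection{Harmonic spinors on $M_i$}

With a suitable orientation, the index theorem gives a harmonic spinor $\phi_i$ of positive chirality. Normalize it by $\fint|\phi_i|^2=1$. The Lichnerowicz formula and the refined Kato inequality $4|\nabla|\phi_i||^2\le3|\nabla\phi_i|^2$ give
\begin{equation}\label{lich}
0=\fint_{M_i}\left(4|\nabla\phi_i|^2+S|\phi_i|^2\right)\ge\fint_{M_i}|\nabla\phi_i|^2-\frac1i .
\end{equation}
Where $\Ric\ge-\kappa$, a harmonic spinor satisfies $\Delta|\phi|\ge-\kappa|\phi|$, so it is locally bounded in terms of its $L^1$-norm.

A \emph{blowup} is a sequence $(p_i,\rho_i)$, with $p_i\in M_i$ and $0<\rho_i\le1$, such that $(M_i,\rho_i^{-2}g_i,p_i)$ converges to a pointed space $(Y,p)$. We call it \emph{parallel} if, after multiplying the $\phi_i$ by constants, we have in the rescaled metrics
\[
\int_{B_R(p_i)}\left(|\nabla\phi_i|^2+(|\phi_i|-1)^2\right)\longrightarrow0\qquad\text{for every }R.
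\]
We then call $Y$ a \emph{parallel limit}. By \eqref{lich} and the Poincar\'e inequality, the limit $X$ of the unscaled $M_i$ is a parallel limit. By a diagonal argument, tangent cones and asymptotic cones of parallel limits are parallel limits.

\subsection{Harmonic charts}

\begin{lem}\label{transform}
If $\delta$ is small, $\Ric\ge-\delta$, and $u:B_3(p)\to\R^4$ is a smooth $\delta$-approximation to $B_3(0)$ with $|\Delta u|\le\delta$, then $u$ maps $B_2(p)$ diffeomorphically onto an open set containing $B_1(0)$.
\end{lem}

\begin{proof}
Let $y\in B_2(p)$ and $r\le\frac12$. Suppose that $T(u-u(y))$ is an $\eps r$-approximation on $B_r(y)$, where $T\in GL_4(\R)$ has operator norm at most $1/r$. We claim that the same holds on $B_{\theta r}(y)$ for some $T'$ with $|T'T^{-1}-I|\le C\eps$. Here $\theta$ is a small universal constant, $\eps\ll\theta$, and $\delta$ is small in terms of $\eps$.

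If not, rescale and let $\delta\to0$. By (F1) and (F3), we obtain a harmonic map $w$ on the Euclidean unit ball, with $w(0)=0$, that is $C\eps$-close to an orthogonal map $O$. Then $|dw_0-O|\le C\eps$, and $|w(z)-dw_0z|\le C\eps\theta^2$ on $B_\theta$. If $C\theta\le\frac1{100}$, then $T'=O\,dw_0^{-1}T$ works far out in the sequence. This proves the claim.

Iterating gives such a matrix at each scale $r=\theta^j/2$, with norm $O(r^{-1/2})$. Since $\eps\ll\theta$, the map $u$ is injective. Since $u$ is smooth, letting $j\to\infty$ shows that $du_y$ is invertible. The image is open and its boundary is close to $\partial B_2(0)$, so it contains $B_1(0)$.
\end{proof}

\begin{lem}\label{smooth}
There is a $c>0$ such that the following holds for small $\delta$. Let $W$ be a Riemannian $4$-manifold with a positive $1$-Lipschitz function $\ell$, such that the injectivity radius is at least $\ell$ and $\ell^{2+j}|\nabla^j\Rm|\le1$ for $j\le3$. Let $Z$ be a compact subset of a complete Riemannian $4$-manifold, and let $f$ be a $W$-valued map, not necessarily continuous. Suppose that for each $y\in Z$, with $r=\ell(f(y))$, we have $\Ric\ge-r^{-2}$ on $B_r(y)$, and $f$ is a $\delta r$-approximation from $B_r(y)$ to $B_r(f(y))$.

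Then there is a smooth map $F$, within $\Psi r$ of $f$, that is an embedding on $B_{cr}(y)$ for each $y\in Z$. If $W$ is flat, then also $r|\Delta F|\le\Psi$ in local Euclidean coordinates.
\end{lem}

\begin{proof}
Cover a neighborhood of $Z$ by balls $B_\alpha$, whose radii are a small fixed multiple of $r$ and whose tenfold enlargements have bounded overlap. Choose a subordinate partition of unity with $r|\nabla\chi_\alpha|+r^2|\Delta\chi_\alpha|\le C$. Let $w_\alpha$ be harmonic coordinates on $W$ near $f(B_\alpha)$. By (F3), there is a harmonic map $u_\alpha$ on $5B_\alpha$ within $\Psi r$ of $w_\alpha\circ f$. Let $F$ be the center of mass of the maps $w_\alpha^{-1}\circ u_\alpha$, with weights $\chi_\alpha$.

In coordinates, $F$ is a function of the $u_\alpha$ and $\chi_\alpha$ with controlled $C^2$-norm. Hence $r|\Delta F|\le C$. Lemma \ref{transform} applies at scale $cr$ if $c$ is small and $\delta$ is much smaller.

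If $W$ is flat, take the $w_\alpha$ to be Euclidean. In a common chart $F=\sum\chi_\alpha u_\alpha$. The differences $u_\alpha-u_\beta$ are harmonic and of size $\Psi r$, so their gradients are at most $\Psi$. This gives the last assertion.
\end{proof}

A sequence of \emph{almost flat charts} over an open set $\Omega\subset\R^4$ is a sequence of harmonic diffeomorphisms $x$ onto open sets exhausting $\Omega$. We require that their domains have $\Ric\ge-\kappa$ with $\kappa\to0$, and that near each point of $\Omega$ they are $o(1)$-approximations on a ball of fixed size. We suppress the index and use $x$ as coordinates. Put $h=G-I$ and let $dv$ be the Riemannian measure. The matrix $G$ is locally bounded above, but may be nearly degenerate. In any case,
\begin{equation}\label{measure}
dx=(\det G)^{1/2}dv=\left(1+\tfrac12\tr h+O(|h|^2)\right)dv .
\end{equation}
Since $|G^{-1}|\det G\le C$, the coordinate derivatives of any function $u$ satisfy
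\begin{equation}\label{w11}
|\partial u|\,dx\le C|\nabla u|\,dv .
\end{equation}

\begin{lem}\label{linear}
Consider a sequence of almost flat charts.
\begin{enumerate}
\item Let $Z,Z'\subset\Omega$ be compact, with $Z$ in the interior of $Z'$, and suppose that $\kappa+\int_{Z'}|h|\,dv\le\eta$. Far out in the sequence we have, on $Z$ and with $C=C(Z,Z')$,
\[
G\le(1+C\eta)I,\qquad \|h\|_{L^{3/2}(dv)}+\int\left(|\nabla^2x|+|\nabla^2x|^2\right)dv\le C\eta .
\]
In particular, $\int_Z|h|^2dv\le C\eta^{3/2}$.
\item Suppose that $\eta\to0$, $\kappa=o(\eta)$, and $\int|h|\,dv=O(\eta)$ on each compact set. Then $h/\eta$ subconverges in $L^1_{loc}(dx)$ to a matrix function $\dot h$, which satisfies the Euclidean distributional relations
\begin{equation}\label{lineq}
\Delta\dot h\ge0\ \text{ as a matrix},\qquad \dv\dot h=\tfrac12\,d\tr\dot h .
\end{equation}
Integrals of $h/\eta$ and $|h|/\eta$ have the same limits for $dv$ as for $dx$.
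\end{enumerate}
\end{lem}

\begin{proof}
Bochner's formula gives the matrix inequality
\begin{equation}\label{bochner}
\Delta G+2\kappa G\ge2\left(\langle\nabla^2x^a,\nabla^2x^b\rangle\right)_{ab}\ge0 .
\end{equation}
The upper bound on $G$ follows from the mean value inequality, applied to $(G(e,e)-1)_+$ for unit vectors $e$. For a test function $\xi(x)$, the Laplacian $G^{ab}\partial_a\partial_b\xi$ is bounded. Integrating \eqref{bochner} against $\xi$ therefore bounds the local integrals of $|\Delta h|$ and $|\nabla^2x|^2$ by $C\eta$.

On a small ball, write $h$ as the Green potential of $\Delta h$ plus a harmonic function. The Green function is $O(d^{-2})$, and its gradient is $O(d^{-3})$ in the interior. Hence $\|h\|_{3/2}+\|\nabla h\|_1\le C\eta$ on a smaller ball. Where $|h|\le\frac12$, the formula for the Christoffel symbols gives $|\nabla^2x|\le C|\nabla h|$. The remaining set has volume at most $C\eta$, and there we use Cauchy--Schwarz. This proves (1).

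By \eqref{w11}, the sequence $h/\eta$ is locally bounded in $W^{1,1}(dx)$, so it subconverges. All terms quadratic in $h$ have integral $o(\eta)$. This allows us to interchange $dv$ and $dx$, and gives $\Delta\dot h\ge0$ from \eqref{bochner}. Finally, harmonicity and \eqref{measure} give
\[
0=\int G^{ab}\partial_b\xi\,dv-\int\partial_a\xi\,dx=\int\left(h^{ab}-\tfrac12\delta^{ab}\tr h\right)\partial_b\xi\,dv+o(\eta).\qedhere
\]
\end{proof}

\subsection{Parallel limits}

Let $J=(J_0,\dots,J_3)$ be the matrices of left multiplication by $1,i,j,k$ on the quaternions. Define the manifold
\[
\cP=\left\{(AJ_\alpha A^t)_{\alpha=0}^3:\ A\in GL_4(\R)\right\},
\]
and put $Q(P)=(\det P_0)^{-1/2}P$. A $\cP$-valued function describes a metric $P_0^{-1}$ together with an almost hyperhermitian triple. The equation
\begin{equation}\label{hk}
\partial_b\,Q(P)_\alpha^{ab}=0
\end{equation}
says that the coordinates are harmonic and the three self-dual forms are closed. A smooth solution is hyperk\"ahler \cite[Lemma 6.8]{Hi87}.

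\begin{lem}\label{symbol}
Equation \eqref{hk} has injective symbol.
\end{lem}

\begin{proof}
We may work at $P=J$. A tangent vector has the form $\dot P_\alpha=BJ_\alpha+J_\alpha B^t$, and $dQ(\dot P)_\alpha=\dot P_\alpha-(\tr B)J_\alpha$. Suppose that these four matrices annihilate some $\xi\ne0$. Then $BJ_\alpha\xi=J_\alpha w$, where $w=(\tr B)\xi-B^t\xi$. Hence $B$ commutes with the $J_\alpha$, and so is the sum of a scalar $t$ and a skew matrix. This gives $\dot P=2tJ$ and $dQ(\dot P)=-2tJ$. Thus $t=0$.
\end{proof}

A positive spinor $\phi$ determines three self-dual forms $\omega_\alpha$, quadratic in $\phi$. They are $|\phi|^2$ times the forms of an almost hyperhermitian triple. In a harmonic chart, put $P_0=G$ and $P_\alpha^{ab}=\omega_\alpha(\nabla x^a,\nabla x^b)$. Where $\phi$ and $G$ are bounded, we have
\begin{gather}
\operatorname{dist}(P,\cP)\le C\,\big||\phi|-1\big|,\qquad |\nabla P|\le C\left(|\nabla^2x|+|\nabla\phi|\right),\label{P1}\\
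\left|\int P_\alpha^{ab}\partial_b\xi\,dv\right|\le C\int|\xi||\nabla\phi|\,dv\qquad\text{for test functions }\xi.\label{P2}
\end{gather}
The last inequality follows by integration by parts, since $dx^a\wedge d\xi$ is exact.

\begin{lem}\label{step}
There are $\theta\in(0,\frac12)$ and $C<\infty$ such that the following holds for small $\eta$. Suppose that $x:B_2(p)\to\R^4$ and $\phi$ are harmonic, $\Ric\ge-\eta^2$, and
\[
\fint_{B_2(p)}|G-I|\le\eta,\qquad \fint_{B_2(p)}\left(|\nabla\phi|+\big||\phi|-1\big|\right)\le\eta^2 .
\]
Then $P$ has mean oscillation at most $C\eta$ on $B_1(p)$, and there is a matrix $T$ with $|T-I|\le C\eta$ and $\fint_{B_{2\theta}(p)}|TGT^t-I|\le\eta/2$.
\end{lem}

\begin{proof}
Consider a sequence with $\eta\to0$ and $x(p)=0$. By (F4) and Lemma \ref{transform}, it gives almost flat charts. The first assertion follows from Lemma \ref{linear}, \eqref{P1} and the Poincar\'e inequality. After an orthogonal change of coordinates, we therefore have $\int_{B_1}|P-J|\,dv\le C\eta$.

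By \eqref{w11}, $(P-J)/\eta$ subconverges in $L^1(B_{1/2},dx)$ to some $\dot P$, which takes values in $T_J\cP$ by \eqref{P1}. As $P$ is bounded,
\[
\int|P-J||h|\,dv\le\|P-J\|_3\|h\|_{3/2}=o(\eta).
\]
Subtract $\int J_\alpha^{ab}\partial_b\xi\,dx=0$ from the integral in \eqref{P2}, use \eqref{measure} and divide by $\eta$. In the limit, $\dot P$ solves the linearization of \eqref{hk} at $J$. By Lemma \ref{symbol} it is smooth, and $|\dot P|+|\partial\dot P|\le C$ on $B_{1/4}$. Hence
\[
\fint_{B_{2\theta}(p)}|G-I-\eta\dot P_0(0)|\,dv\le(C\theta+o(1))\eta,
\]
with $C$ independent of $\theta$. Take $\theta$ small and $T=(I+\eta\dot P_0(0))^{-1/2}$.
\end{proof}

\begin{lem}\label{regular}
Let $(Y,y)$ be a parallel limit of rescaled metrics with $\Ric\ge-\delta$, and suppose that $B_{10}(y)$ is $\delta$-close to a Euclidean ball. If $\delta$ is small, then $B_{1/2}(y)$ is a smooth hyperk\"ahler manifold, with uniform bounds of all orders in harmonic coordinates.
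\end{lem}

\begin{proof}
Choose harmonic $\Psi$-approximations $x_i$ on $B_8(y_i)$, where $y_i\to y$, and fix a small $\eta_0$. Apply Lemma \ref{step} repeatedly around each $z\in B_2(y_i)$, at the scales $\theta^j$ and with $\eta=2^{-j}\eta_0$. For fixed $j$, the hypothesis on $\phi_i$ holds for all large $i$. We obtain matrices $T_{z,j}$, within $C\eta_0$ of $I$, such that
\begin{equation}\label{campanato}
\fint_{B_{\theta^j}(z)}\left(|P-\overline P|+|T_{z,j}GT_{z,j}^t-I|\right)dv\le C2^{-j}\eta_0 ,
\end{equation}
where $\overline P$ is the average over the ball.

By \eqref{w11}, the functions $P$ subconverge in $L^1(dx)$. By \eqref{campanato} and Campanato's criterion, the limit $P_\infty$ is H\"older continuous, with a uniform bound. It is $\cP$-valued, and $P_{\infty,0}$ is close to $I$. By (F4), $T_{z,j}x_i$ is an approximation at scale $\theta^j$, with relative error tending to zero as $j\to\infty$. Thus the limit of the $x_i$ identifies the length metric of $Y$ locally with the Riemannian metric $P_{\infty,0}^{-1}$.

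Let $\zeta$ be a cutoff function on matrices, supported where $G\ge\frac12I$ and equal to $1$ near the range of $P_{\infty,0}$. By \eqref{campanato}, the $dv$-measure of $\{\zeta(G)\ne1\}$ tends to zero. Hence \eqref{P2} gives \eqref{hk} for $P_\infty$. The functions $\zeta(G)P$ are bounded in $W^{1,2}(dx)$, so $P_\infty\in W^{1,2}$.

In local coordinates $w$ on $\cP$, equation \eqref{hk} reads $A^b(w)\partial_bw=0$. It implies $\partial_c(A^c(w_0)^tA^b(w)\partial_bw)=0$. For $w$ near $w_0$ this system satisfies the Legendre--Hadamard condition, by Lemma \ref{symbol}. Schauder estimates and bootstrapping finish the proof.
\end{proof}

So the regular set of a parallel limit is open, smooth and Ricci-flat. The triples found in different charts agree, since they are limits of the same forms and harmonic functions converge strongly in $W^{1,2}$. Hence the regular set has a global parallel triple of complex structures.

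\begin{prop}\label{orbifold}
A parallel limit $Y$ is a Ricci-flat orbifold with finitely many singular points. It is either compact or ALE.
\end{prop}

\begin{proof}
Suppose that a singular cone $\R^j\times C(Z)$ with $j\ge1$ is a parallel limit, and take $j$ maximal. Then $j\le2$ by (F1), and the cone is regular off its axis. So $Z$ is a circle of length less than $2\pi$ or a round $\R P^2$. In both cases the regular set has nontrivial holonomy. But a parallel vector field along $\R^j$ and its images under the three complex structures form a parallel frame. This is a contradiction.

It follows that any cone that is a parallel limit has a smooth Einstein link. It is thus $\R^4/\Gamma$, with $\Gamma$ acting freely on $S^3$. By Lemma \ref{regular}, all small annuli around a point of $Y$ are smoothly close, after rescaling, to annuli in such cones. The same is true of all large annuli if $Y$ is noncompact. In particular, there are finitely many singular points.

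The radial vector fields on these annuli can be patched, so the region between any two cross-sections is a product. The boundary terms in its Chern--Gauss--Bonnet formula are bounded. Hence $\int|\Rm|^2<\infty$ near each singular point and near infinity. We now apply two results of Bando, Kasue and Nakajima \cite[Theorems 5.1 and 1.5]{BKN89}; see also \cite{Ba90} for orbifolds. For a Ricci-flat $4$-dimensional metric with $L^2$ curvature, Euclidean volume bounds and a Sobolev inequality, an isolated singularity with connected punctured neighborhoods is a smooth orbifold point, and an end is ALE.
\end{proof}

\subsection{Necks}

Fix a cone $\cC=\R^4/\Gamma$ with vertex $o$, where $\Gamma$ has order $m>1$ and acts freely on $S^3$. Constants may now depend on $\Gamma$. Fix a metric inducing pointed Gromov--Hausdorff convergence. A complete pointed manifold $(M,g,p)$ has a \emph{$\delta$-neck on $[a,b]$} if $\Ric\ge-\delta b^{-2}$ and $(M,r^{-2}g,p)$ is within $\delta$ of $(\cC,o)$ for all $r\in[a,b]$. Write $d_p=d(p,\cdot)$ and $A_r=\{r<d_p<4r\}$.

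\begin{lem}\label{neck}
For small $\delta$, a $\delta$-neck on $[a,b]$ carries the following structures.
\begin{enumerate}
\item A map $f$ to $\cC$ that restricts to a $\Psi r$-approximation from $B_{r/\Psi}(p)$ to $B_{r/\Psi}(o)$, for each $r\in[a,b]$.
\item A $\Gamma$-cover of a domain containing $\{\Psi a\le d_p\le b/\Psi\}$, an equivariant harmonic map $x$ from the cover to $\R^4$, and matrices $T_r$ commuting with $\Gamma$, for $r\in[a,b]$, with $\fint_{A_r}T_rGT_r^t=I$. Here $A_r$ also denotes its lift. For any sequence with $\delta\to0$ and any choices of $r$, rescaling by $1/r$ turns suitable restrictions of the maps $T_rx$ into almost flat charts over $\R^4\setminus\{0\}$, with $|T_rx|/d_p\to1$ locally uniformly.
\end{enumerate}
\end{lem}

\begin{proof}
A $\delta$-neck on $[a,b]$ is a $\Psi$-neck on a larger interval $[a',b']$, with $a'/a$ and $b/b'$ at most $\Psi$. Choose an approximation $f_j$ at each dyadic scale $2^j$ in this interval. By compactness, consecutive ones differ by an isometry of $\cC$, up to $\Psi2^j$. Adjust them successively by these isometries. Put $f=f_j$ on $\{2^j\le d_p<2^{j+1}\}$, and $f=o$ on the remaining core. This proves (1), also on $[a',b']$.

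Lemma \ref{smooth}, with $W=\cC\setminus\{o\}$ and $\ell$ a small multiple of $|z|$, replaces $f$ by an embedding $F$ with $d_p|\Delta F|\le\Psi$. Pull back the cover $\R^4\setminus\{0\}\to\cC\setminus\{o\}$ to $\{a'\le|F|\le b'\}$, and let $\tilde F$ be the lift of $F$. Let $x$ be the harmonic map equal to $\tilde F$ on the outer boundary and to $0$ on the inner boundary. The function $|x-\tilde F|$ descends to $M$. It is at most $a'$ on the boundary, and its Laplacian is at least $-\Psi/d_p$. The Green function bound gives $|x-\tilde F|\le\Psi b'$.

We iterate inward as in Lemma \ref{transform}. Suppose that $T$ commutes with $\Gamma$ and that $|Tx-\tilde F|\le\eps r$ on $\{|\tilde F|\le r\}$. If $\delta$ and $a'/r$ are small in terms of $\eps$, then the same holds at scale $\theta r$, for another $T$. Indeed, a limit of counterexamples is an equivariant harmonic map $w$ on the punctured unit ball, within $\eps$ of the identity. It extends across the origin. Equivariance implies that $w(0)=0$ and that $dw_0$ commutes with $\Gamma$. Also $|dw_0^{-1}w(z)-z|\le C\eps|z|^2$ near $0$. This gives the required estimate for $dw_0^{-1}Tx$ on $\{\eps\theta r/10\le|\tilde F|\le\theta r\}$. Further in, it follows from the maximum principle, because $x$ vanishes on the inner boundary.

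We may let $\eps\to0$ with $\delta$. Given $r\in[a,b]$, take the matrix belonging to a scale $Rr$, where $R\to\infty$ slowly. Lemma \ref{transform} shows that this gives almost flat charts. Finally, multiply on the left by the inverse square root of $\fint_{A_r}TGT^t$, which commutes with $\Gamma$ and is close to $I$.
\end{proof}

Put $\eta(r)=\fint_{A_r}|T_rGT_r^t-I|$, so that $\eta(r)\le\Psi$. Averaging over $A_r\cap A_{2r}$ shows that the singular values of $T_{2r}T_r^{-1}$ are $1+O(\eta(r)+\eta(2r))$. Now let $r$ and $r'$ be dyadic, and let $\Sigma$ be the sum of $\eta$ over the dyadic scales from $r$ to $r'$, inclusive. If $\Sigma\le1$, then $T_{r'}T_r^{-1}$ has singular values $1+O(\Sigma)$, and
\begin{equation}\label{compare}
\fint_{A_{r'}}|T_rGT_r^t-I|\le C\Sigma .
\end{equation}

The decay of $\eta$ rests on a Liouville theorem. Let $\nu=z/|z|$.

\begin{lem}\label{liouville}
Let $h$ be a symmetric matrix function on $\R^4\setminus\{0\}$ that satisfies \eqref{lineq} and
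\[
\fint_{r<|z|<4r}|h|\le C\left(r^{-5/2}+r^{1/2}\right)\qquad\text{for all }r>0.
\]
Suppose that for almost every $t>0$,
\begin{equation}\label{liniso}
\fint_{\partial B_t}\left(\tr h-h(\nu,\nu)\right)\le\frac34\fint_{B_t}\tr h .
\end{equation}
Then $h$ is constant.
\end{lem}

\begin{proof}
The $O(4)$-average of $h$ has the form $\beta I+u\,\nu\nu^t$, where $\beta$ and $u$ are functions of $t=|z|$. Its trace is $\tau=4\beta+u$. Let $\bar\tau(t)$ be the average of $\tau$ over $B_t$. The divergence equation gives, in distributions,
\[
t\tau'=3(tu'+4u),\qquad \beta'=\frac{\tau'}6+\frac ut .
\]
Integrating the first relation gives $u=(\tau-\bar\tau)/3$, since the growth bound excludes a multiple of $t^{-4}$. Inequality \eqref{liniso} says that $\tau-u\le\bar\tau$. Hence $\tau\le\bar\tau$.

On the other hand, $\Delta(\nu\nu^t)=t^{-2}(2I-8\nu\nu^t)$. So the tangential eigenvalue of the Laplacian of the average is
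\[
\beta''+\frac{3\beta'}t+\frac{2u}{t^2}=\frac16\left(\tau''+\frac{5\tau'}t\right).
\]
It is nonnegative, so $t^5\tau'$ is nondecreasing. If $t^5\tau'$ were negative somewhere, then $\tau\ge ct^{-4}$ near $0$, contrary to the growth bound. Thus $\tau$ is nondecreasing. Together with $\tau\le\bar\tau$, this makes $\tau$ constant.

The nonnegative measure $\Delta\tr h$ now has zero rotational average, so it vanishes. Since $\Delta h\ge0$, we get $\Delta h=0$. The growth bound leaves only $h=A+B|z|^{-2}$, with $A$ and $B$ constant. The divergence equation gives $B=\frac12(\tr B)I$, and so $B=0$.
\end{proof}

\begin{prop}\label{decay}
For all small $\delta$ the following holds. Let $(M_i,p_i)$ have $\delta$-necks on $[1,b_i]$, where $b_i\to\infty$, and suppose that
\begin{equation}\label{avr}
\liminf_{i\to\infty}\cV(p_i,R)\ge\frac1m\qquad\text{for every }R.
\end{equation}
If the limits $\eta_j=\lim_i\eta_i(2^j)$ exist for all $j\ge0$, then $\sup_j2^{5j/2}\eta_j<\infty$.
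\end{prop}

\begin{proof}
We first note that smooth domains $\Omega\subset B_L(p_i)$, for fixed $L$, satisfy
\begin{equation}\label{iso}
m\area(\partial\Omega)\ge(1-o(1))\,4c_4^{1/4}(m\vol\Omega)^{3/4},
\end{equation}
uniformly as $i\to\infty$. This is the argument of \cite{BK23}. Apply the Brunn--Minkowski inequality \cite[Proposition 2.1]{St06} to $\Omega$ and $B_R(p_i)$. Their set of $t$-intermediate points lies in the $t(R+L)$-neighborhood of $\Omega$. Differentiating at $t=0$ gives
\[
\frac{(R+L)\area(\partial\Omega)}{4\vol(\Omega)^{3/4}}\ge(1-o(1))\vol(B_R(p_i))^{1/4}-2\vol(\Omega)^{1/4}.
\]
Now use \eqref{avr}, and take $R$ large.

\emph{Choice of scale.} Suppose that $2^{5j/2}\eta_j$ is unbounded. For a large $q$, let $j$ maximize
\[
2^{5q/2}\,\eta_j\min\left(2^{5(j-q)/2},\,2^{-(j-q)/2}\right).
\]
The maximum exists because the $\eta_j$ are bounded. It tends to infinity with $q$ and is at most $2^{5j/2}\eta_j$. So we can find $j$, with $j$ and $2^{5j/2}\eta_j$ as large as we please, such that
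\begin{equation}\label{growth}
\eta_l\le\eta_j\max\left(2^{-5(l-j)/2},\,2^{(l-j)/2}\right)\qquad\text{for all }l\ge0 .
\end{equation}

Assume now that the proposition fails for $\delta=\delta_n\to0$. For each $n$, choose such a $j\ge n$ with $2^{5j/2}\eta_j\ge n$, and put $\eta=\eta_j$. Then choose $i$ so large that
\begin{itemize}
\item $\eta_i(2^j)\ge\eta/2$, and the numbers $\eta_i(2^l)$ obey \eqref{growth} up to a factor of $2$ for $l\le j+n$,
\item $\Ric\ge-4^{-j}\eta/n$, and
\item \eqref{iso} holds in $B_{n2^j}(p_i)$ with error at most $\eta/n$.
\end{itemize}
Rescale the radius $2^j$ to $1$, use the chart normalized at that scale, and let $n\to\infty$. Then $\eta\to0$. Put $\epsilon=\eta^{1/3}$, and note that $\epsilon\gg2^{-j}$ and $\eta\epsilon^{-5/2}\to0$. For fixed $R$ and $\epsilon/8\le r\le R$, inequality \eqref{compare} gives
\begin{equation}\label{hbound}
\fint_{A_r}|h|\,dv\le C\eta\left(r^{-5/2}+r^{1/2}\right).
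\end{equation}
The singular values of $T_rT_1^{-1}$ tend to $1$ uniformly in this range. So $x$ is an embedding there, with $G\le C$ and $|x|=(1+o(1))d_p$. By Lemma \ref{linear}, $h/\eta$ subconverges to a solution $\dot h$ of \eqref{lineq} with the growth required in Lemma \ref{liouville}. By the normalization, $\dot h$ has mean zero on $\{1<|z|<4\}$, and it is not identically zero.

\emph{The linearized isoperimetric inequality.} Let $\Omega_t\subset M_i$ be the domain containing $p_i$ and bounded by $\{|x|=t\}/\Gamma$. We have $\vol\Omega_\epsilon=O(\epsilon^4)=o(\eta)$. By \eqref{hbound}, the integral of $|h|$ over $\{\epsilon<|x|<s\}$ is at most $C\eta s^{3/2}$ for $s\le1$. Hence \eqref{measure} gives
\[
m\vol\Omega_t=c_4t^4\left(1-\frac\eta2\fint_{B_t}\tr\dot h\right)+o(\eta),
\]
locally uniformly in $t>0$. For a test function $\xi\ge0$ on $(0,\infty)$, the coarea formula gives
\begin{align*}
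&m\int\xi(t)\area(\partial\Omega_t)\,dt=\int\xi(|x|)\,G(\nu,\nu)^{1/2}dv\\
&\qquad=\int\xi(t)\,4c_4t^3\left(1-\frac\eta2\fint_{\partial B_t}\big(\tr\dot h-\dot h(\nu,\nu)\big)\right)dt+o(\eta).
\end{align*}
Substitute these expansions into \eqref{iso}, whose error is $o(\eta)$. The leading terms cancel, and the terms of order $\eta$ give \eqref{liniso} for $\dot h$. By Lemma \ref{liouville}, $\dot h$ is constant. This contradicts the normalization.
\end{proof}

\subsection{Spinors on the bubbles}

For a harmonic spinor $\phi$, define the frequency
\[
\cF(r)=\frac{r^2\int_{B_r(p)}|\nabla\phi|^2}{\int_{B_r(p)}|\phi|^2},
\]
and put $K=2^9$.

\begin{lem}\label{frequency}
There are $\eps_1>0$ and $C<\infty$ such that the following holds for small $\delta$. Consider a $\delta$-neck on an interval containing $[r/K^2,r]$, where $r$ is dyadic, and let $\Ric\ge-\kappa$ with $\kappa r^2\le\delta$. If $\cF(r)\le\eps_1$, then
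\[
\fint_{B_{r/K}(p)}|\phi|^2\ge\frac12\fint_{B_r(p)}|\phi|^2,\qquad \cF(r/K)\le\frac12\cF(r)+C\bar\eta .
\]
Here $\bar\eta$ is $\kappa r^2$ plus the sum of $\eta(s)$ over dyadic $s\in[r/K^2,r]$.
\end{lem}

\begin{proof}
Normalize so that $r=1$ and $\fint_{B_1(p)}|\phi|^2=1$. The first assertion follows from the Poincar\'e inequality for $|\phi|$. On $B_{3/4}(p)$ we have $|\phi|\le C$. Use the chart normalized at scale $1$, and put $e=|h|+|\nabla^2x|+|\nabla^2x|^2$. By \eqref{compare} and Lemma \ref{linear},
\begin{equation}\label{error}
\int_{2/K\le|x|\le1/2}e\,dv\le C\bar\eta .
\end{equation}
Fix a small $\eps>0$. For small $\delta$ we also have $\big|\nabla|x|\big|\le1+\eps$ on this region.

Let $t\in[2/K,1/2]$. Let $\Sigma_t=\{|x|=t\}$ be the sphere in the cover, with outward unit normal $n$, and let $\Omega_t$ be as before. Put $E(t)=m\int_{\Omega_t}|\nabla\phi|^2$. The Lichnerowicz formula gives
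\begin{equation}\label{flux}
E(t)\le\int_{\Sigma_t}\operatorname{Re}\langle\nabla_n\phi,\phi\rangle+C\kappa .
\end{equation}

The covering annulus is simply connected, so the Gram--Schmidt frame of the $\nabla x^a$ trivializes its spinor bundle. Let $\zeta$ be a smooth function of $h$, with values in $[0,1]$, equal to $1$ for $|h|\le\eps/2$ and to $0$ for $|h|\ge\eps$. On its support, the metric is within $C\eps$ of the Euclidean one, with $C$ independent of $\eps$. There the connection form and $\nabla\zeta$ are bounded by $C_\eps|\nabla^2x|$. Let $\sigma$ be the Euclidean average of $\zeta\phi$ over $\Sigma_t$, regarded as a constant spinor. In the second slot of \eqref{flux}, write
\[
\phi=\zeta\sigma+\zeta(\zeta\phi-\sigma)+(1-\zeta^2)\phi .
\]

Let $D$ be the Dirac operator. The operator $B=\nabla_n+n\cdot D$ involves only tangential derivatives and is symmetric on $\Sigma_t$. As $D\phi=0$, the first term contributes $\int\operatorname{Re}\langle\phi,B(\zeta\sigma)\rangle\le C_\eps\int_{\Sigma_t}e$. The third term is supported where $|h|\ge\eps/2$, so it contributes at most $\eps t\int_{\Sigma_t}|\nabla\phi|^2+C_\eps\int_{\Sigma_t}e$.

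For the second term we use the first eigenvalue $3/t^2$ of the round sphere. It gives
\[
\int_{\Sigma_t}\zeta^2|\zeta\phi-\sigma|^2\le(1+C\eps)\frac{t^2}3\int_{\Sigma_t}|\nabla^{\mathrm{tan}}\phi|^2+C_\eps\int_{\Sigma_t}e .
\]
Combining this with $ab\le\frac t{2\sqrt3}a^2+\frac{\sqrt3}{2t}b^2$, we see that the second term contributes at most
\[
(1+C\eps)\frac t{2\sqrt3}\int_{\Sigma_t}|\nabla\phi|^2+C_\eps\int_{\Sigma_t}e .
\]

By the coarea formula, $\int_{\Sigma_t}|\nabla\phi|^2\le(1+\eps)E'(t)$. Since $2\sqrt3>3$, we can fix $\eps$ so that
\[
E(t)\le\frac t3E'(t)+C\kappa+C\int_{\Sigma_t}e .
\]
Integrate $(t^{-3}E)'$ from $2/K$ to $1/2$ and use \eqref{error}. This gives
\[
\int_{B_{1/K}(p)}|\nabla\phi|^2\le64K^{-3}\int_{B_1(p)}|\nabla\phi|^2+C\bar\eta .
\]
By the first assertion and volume comparison, the integral of $|\phi|^2$ over $B_{1/K}(p)$ is at least $\frac14K^{-4}$ times its integral over $B_1(p)$. Hence $\cF(1/K)\le256K^{-1}\cF(1)+C\bar\eta$.
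\end{proof}

We return to our sequence of counterexamples.

\begin{prop}\label{propagate}
For all small $\delta$, depending on $\Gamma$, the following holds. Let $(p_i,\rho_i)$ be a parallel blowup whose limit has tangent cone $\cC$ at its basepoint. Suppose that $(M_i,p_i)$ has a $\delta$-neck on $[r_i,\tau\rho_i]$, where $\tau>0$ is fixed and $r_i/\rho_i\to0$. Then a subsequence of $(p_i,r_i)$ is a parallel blowup.
\end{prop}

\begin{proof}
Rescale $r_i$ to $1$, and put $b_i=\tau\rho_i/r_i$. The density of $\cC$ is $1/m$, so volume convergence and the Bishop--Gromov inequality give \eqref{avr}. Thus Proposition \ref{decay} applies to a subsequence.

Let $K^{l_i}$ be the largest power of $K$ that is at most $b_i$. Since $(p_i,\rho_i)$ is parallel, $\cF_i(K^{l_i})\to0$. Take $\delta$ so small that $C\bar\eta\le\eps_1/2$ in Lemma \ref{frequency}. Downward induction then gives $\cF_i(K^l)\le\eps_1$ for $1\le l\le l_i$.

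Put $a_l=\limsup_i\cF_i(K^l)$. Lemma \ref{frequency} and Proposition \ref{decay} give $a_l\le\frac12a_{l+1}+C'K^{-5l/2}$, where $C'$ may depend on the sequence. Since the $a_l$ are bounded, it follows that $a_l\le2C'K^{-5l/2}$.

Normalize $\phi_i$ by $\fint_{B_K(p_i)}|\phi_i|^2=1$. By Lemma \ref{frequency}, $\fint_{B_{K^l}(p_i)}|\phi_i|^2\le2^l$. Therefore
\[
\limsup_{i\to\infty}\int_{B_{K^l}(p_i)}|\nabla\phi_i|^2\le CK^{2l}\,2^l\,a_l\le C''\left(\frac2{\sqrt K}\right)^l .
\]
The left side is nondecreasing in $l$, and the right side tends to zero. So the left side vanishes for every $l$. The Poincar\'e inequality now gives $|\phi_i|\to1$ in $L^2$ on each ball.
\end{proof}

\begin{cor}\label{all}
The limit of any blowup $(p_i,r_i)$ is either $\R^4$ or a parallel limit. In particular, it is a Ricci-flat orbifold as in Proposition \ref{orbifold}.
\end{cor}

\begin{proof}
Let $(p_i,\rho_i)$ be a parallel blowup with $\rho_i\ge r_i$, for example $\rho_i=1$. We use induction on the order $m$ of the local group at the basepoint of its limit. We may assume that $r_i/\rho_i\to0$. If $m=1$, then the limit of $(p_i,r_i)$ is $\R^4$ by (F1).

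Let $m>1$, with tangent cone $\cC$. Up to isometry there are finitely many flat cones whose group has order at most $m$. Take $\delta$ as in Proposition \ref{propagate}, and smaller than the distances between these cones. For a small fixed $\tau$, let $s_i$ be the least number such that $(M_i,p_i)$ has a $\delta$-neck on $[s_i,\tau\rho_i]$. It is positive because $M_i$ is smooth, and $s_i/\rho_i\to0$. If $r_i\ge s_i$, then Proposition \ref{propagate} finishes the proof.

Otherwise, apply the proposition to $s_i$. We obtain a parallel limit $(Y',p')$ at distance exactly $\delta$ from $(\cC,o)$, with $\cV(p',\cdot)\ge1/m$. If the local group at $p'$ had order at least $m$, then $\cV(p',\cdot)$ would equal $1/m$. Then $Y'$ would be a flat cone with vertex $p'$ and group of order $m$, contrary to the choice of $\delta$. So the order has dropped, and we apply the induction hypothesis to $(p_i,s_i)$.
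\end{proof}

\subsection{Bubble tree}

We build a finite rooted tree whose vertices are blowups. The root has scale $1$ and limit $X$.

Consider a vertex with scales $\rho_i$ and limit $Y$. Let $y\in Y$ be a singular point, with tangent cone $\cC$ and group of order $m$. Choose $y_i\to y$, and choose $\tau_0>0$ so that $B_{2\tau_0}(y)$ contains no other singular point. Fix $\mu\in(\frac1m,\frac1{m-1})$. Let $s_i>0$ be the least radius such that $\cV(q_i,s_i)\le\mu$ for some $q_i\in\overline{B_{\tau_0\rho_i}(y_i)}$. By volume convergence and comparison, $s_i/\rho_i\to0$ and $q_i\to y$. We attach the child $(q_i,s_i)$, with limit $Y'$.

By the minimality of $s_i$, every point of $Y'$ has density at least $\mu$. So the local groups of $Y'$ have order less than $m$, and the construction terminates.

The asymptotic volume ratio of $Y'$ lies in $[1/m,\mu]$ and is the reciprocal of an integer, so it equals $1/m$. Hence any blowup at $q_i$ with $s_i\ll r_i\ll\rho_i$ has constant volume ratio $1/m$. By (F1) and Corollary \ref{all}, its limit is a flat cone with group of order $m$. There are finitely many such cones, and the rescaled manifolds vary continuously with the scale. It follows that $Y'$ is asymptotic to $\cC$, and that for small $\tau$ and large $i$,
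\begin{equation}\label{longneck}
(M_i,q_i)\text{ has a $\Psi(\tau)$-neck on }[s_i/\tau,\,\tau\rho_i].
\end{equation}

For each edge, fix normal coordinates near $y$ and ALE coordinates on the end of $Y'$, both with values in $\cC$. Given an isometry $\alpha$ of $\cC$ and a small $t>0$, replace a neighborhood of $y$ by a truncation of $Y'$, identifying annuli by $z\mapsto t\alpha(z)$. Doing this along all edges gives a closed connected manifold, which we call a \emph{gluing} of the tree. Its diffeomorphism type does not depend on the numbers $t$.

\begin{lem}\label{gluing}
For large $i$, the manifold $M_i$ is diffeomorphic to a gluing of the tree.
\end{lem}

\begin{proof}
Fix a small $\tau$. Scale the orbifold $Y_w$ at each vertex $w$ by its scale $s_i^w$, and glue with $t=s_i/\rho_i$. Cut off the two metrics along each edge so that the region $\{s_i/\tau\le|z|\le\tau\rho_i\}$ is exactly conical. In scale-invariant $C^5$-norms this changes them by $\Psi(\tau)$. Call the result $W_i$; the isometries $\alpha$ are chosen next.

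We define $f_i:M_i\to W_i$, starting at the root. Away from the necks \eqref{longneck}, use the approximations to the orbifolds $Y_w$. On each neck, use the map of Lemma \ref{neck}(1). Two pointed approximations to $\cC$ differ by an isometry, up to a small error. So we may compose the neck map with an isometry to make it agree with the outer approximation, up to $\Psi(\tau)\tau\rho_i$, at the outer end. We then choose $\alpha$ so that it agrees with the inner approximation, up to $\Psi(\tau)s_i/\tau$, at the inner end.

Fix a regular point $z_w$ in each $Y_w$. On $W_i$, put
\[
\ell=c'\min_w\left(s_i^w+d(\cdot,z_w)\right).
\]
This function is comparable to $|z|$ on the necks. On the part coming from $Y_w$ it lies between two positive multiples of $s_i^w$, which may depend on $\tau$. For a small $c'$ independent of $\tau$ and $i$, it satisfies the hypotheses of Lemma \ref{smooth}. The error of $f_i$ at scale $\ell$ is $\Psi(\tau)+o(1)$ as $i\to\infty$.

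For $\tau$ small and $i$ large, Lemma \ref{smooth} gives a local diffeomorphism $F_i:M_i\to W_i$, which is a covering map. The preimages of the chosen point of $X$ all lie in a small ball on which $F_i$ is injective. So $F_i$ is a diffeomorphism.
\end{proof}

\subsection{End of the proof}

\begin{lem}\label{almostflat}
For every $\eps>0$, each gluing of the tree has a metric with $|\Ric|\le\eps$, $\vol\ge v/2$ and $\diam\le2$.
\end{lem}

\begin{proof}
We first flatten a Ricci-flat orbifold near a singular point. In normal coordinates, $g=g_0+\gamma$ with $g_0$ Euclidean and $\gamma=O(|z|^2)$. The linearized Ricci tensor of $\gamma$ is $O(|z|^2)$. Let $\chi$ be a radial cutoff that vanishes for $|z|\le\tau^2$, equals $1$ for $|z|\ge\tau$, and satisfies $|z||\partial\chi|+|z|^2|\partial^2\chi|\le C/|\log\tau|$. Then $g_0+\chi\gamma$ is flat near the singular point, and its Ricci tensor is $O(1/|\log\tau|)$.

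Now let $w$ be a vertex other than the root. Glue $Y_w$ to all its descendants and truncate the end. We claim that for every $\eps>0$ this piece has a metric with $|\Ric|\le\eps$ and $\diam\le3$, whose boundary collar is $\{\frac12\le|z|\le1\}\subset\cC$ in rescaled ALE coordinates.

To see this, scale $Y_w$ down and cut off its metric to the flat one on $\{\frac14\le|z|\le\frac12\}$. The Ricci error is arbitrarily small, as $Y_w$ is ALE. Next flatten the metric near each singular point, with $\tau$ small. Finally, insert the pieces belonging to the children, scaled by $\tau^2$. By induction from the leaves, we can choose those pieces to have $|\Ric|\le\eps\tau^4$ before scaling. This proves the claim. Applying the last two steps to $X$ proves the lemma.
\end{proof}

We now use \cite[Corollary 1.2]{KL19}. It states that for each $v'>0$ there is an $\eps'>0$ such that a closed connected spin $4$-manifold with $\widehat A\ne0$, $\vol\ge v'$, $\diam\le1$ and $|\Ric|\le\eps'$ is diffeomorphic to a $K3$ surface. By Lemmas \ref{gluing} and \ref{almostflat}, for large $i$ the manifold $M_i$ has such a metric, with $v'=v/32$. This contradicts the choice of the $M_i$ and proves Theorem \ref{main}. \qed

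\section{Proofs of Theorem \ref{examples} and Corollary \ref{classification}}\label{sect2}

We begin with a local construction. Let $B\subset\R^3$ be a closed ball, with two interior points $p_\pm$ placed symmetrically about its center. Put $u_\pm=1/(2|x-p_\pm|)$. The closed form $*d(u_+-u_-)$ has flux $\mp2\pi$ around $p_\pm$ and no flux through $\partial B$. By subtracting an exact form, we obtain a closed $2$-form $F$ on $B\setminus\{p_\pm\}$ that equals $\pm*du_\pm$ near $p_\pm$ and vanishes near $\partial B$. Let $\vartheta$ be a connection form with curvature $F$ on the corresponding circle bundle. Near $\partial B$ the bundle and the connection are trivial.

Choose a smooth function $u\ge0$ on $B\setminus\{p_\pm\}$ that equals $u_\pm$ near $p_\pm$ and vanishes near $\partial B$. Put
\[
V=1+\delta u,\qquad g_\delta=V\,dx^2+\delta^2V^{-1}\vartheta^2 .
\]
Over a fixed neighborhood of each $p_\pm$ this is exactly a Taub--NUT metric. So it is Ricci-flat there, and extends smoothly when one point is added. Let $Z$ be the resulting compact manifold with boundary.

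Away from these neighborhoods, write locally $\vartheta=dt+A$ and $s=\delta t$. Then
\[
g_\delta=V\,dx^2+V^{-1}(ds+\delta A)^2
\]
is within $C\delta$ of a flat metric in the $C^2$-norm. Hence $|\Ric(g_\delta)|\le C\delta$ on all of $Z$. The diameter is bounded and the volume is comparable to $\delta$. Near $\partial Z$, the metric is that of $B\times S^1_\delta$, where $S^1_\delta$ has length $2\pi\delta$.

Next take the flat orbifold $(T^3\times S^1_\delta)/\{\pm1\}$, with $T^3$ fixed. Choose $k$ balls in $T^3$ such that they and their negatives are pairwise disjoint. Resolve the sixteen singular points by Eguchi--Hanson metrics, as in the Kummer construction. If these are scaled down sufficiently before being cut off, we obtain a metric on the $K3$ surface with $|\Ric|\le\delta$ that contains $k$ disjoint flat regions $B\times S^1_\delta$. Replace each of them by $(Z,g_\delta)$. After rescaling to diameter $1$, the resulting metric satisfies the estimates of Theorem \ref{examples}.

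It remains to identify the manifold. Cut $B$ along the plane midway between $p_+$ and $p_-$. The preimage in $Z$ of each half is a $4$-ball, and the two balls meet along a neighborhood of a Hopf fiber. So $Z$ is a disc bundle over $S^2$. Its boundary is $S^2\times S^1$, and hence $Z\cong S^2\times D^2$. By Gluck's description of the diffeomorphisms of $S^2\times S^1$ \cite{Gl62}, each replacement is a surgery on a circle. In a simply connected $4$-manifold, such a surgery is a connected sum with one of the two $S^2$-bundles over $S^2$ \cite[Section 5.2]{GS99}. It therefore suffices to check that the result is spin.

The circle action on $Z$ has weights $(1,\pm1)$ at a fixed point. It thus lifts to $Spin(4)$ there, and so lifts to the spin structure of $Z$. On the boundary collar, this spin structure is consequently the one given by the translation-invariant frame. The spin structure of the Kummer surface has the same description, since the invariant holomorphic volume form extends over the resolution. The two structures agree, so the manifold is spin. This proves Theorem \ref{examples}. \qed

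\medskip

We now prove Corollary \ref{classification}. By Theorem \ref{examples}, all the listed types occur. Conversely, let $M$ be as in the corollary. Every finite connected cover of $M$ also has almost nonnegative Ricci curvature, so it has $|\widehat A|\le2$ by Gallot's estimate \cite{Ga83}. By Rokhlin's theorem, $\widehat A(M)$ is even. Since $\widehat A$ is multiplicative under covers, $|\widehat A(M)|=2$ and $\pi_1(M)$ has no proper subgroup of finite index. The group $\pi_1(M)$ is finitely generated and virtually nilpotent \cite{KW11}, hence residually finite. So it is trivial.

With a suitable orientation, the intersection form of $M$ is even and has signature $-16$. By Donaldson's theorems \cite{Do86}, $b_2^+(M)\ge3$. The form is therefore that of $K3\,\#\,k(S^2\times S^2)$ with $k=b_2^+(M)-3$. Freedman's theorem \cite{Fr82} gives the homeomorphism. \qed

\end{document}
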